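\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\U}{{\mathcal U}}
\newcommand{\0}{{\mathbf 0}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\hyp}{{\mathbb H}}
\newcommand{\Adot}{\mathbf A^\bullet}
\newcommand{\Ldot}{\mathbf L^\bullet}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\title{Contact Loci, Vanishing Cycles, and Equimultiplicity\footnote{AMS subject classifications 32S15, 32S60, 14E18. Keywords: Thom's $a_f$ condition, contact loci, micro-support, non-splitting, multiplicity.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

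\begin{abstract}
For an arbitrary complex analytic function, we prove that the micro-support of the nearby cycles contains the micro-supports of the direct images of all contact loci and jet schemes. We deduce a non-splitting theorem and an equimultiplicity theorem for critical loci of any dimension.
\end{abstract}

\section{Introduction}

Let $\U\subseteq\C^n$ be open and connected, and let $f:\U\rightarrow\C$ be a non-constant complex analytic function. We write $V$ for its zero set, $\Sigma f$ for its critical locus, $\Sigma:=V\cap\Sigma f$, and $F_x$ for its Milnor fiber at $x\in V$.

Suppose for a moment that the coordinates are $(t,z)\in\C\times\C^{n-1}$, and that $f_c(z):=f(c,z)$ is a deformation of an isolated critical point at $\0$. There are three basic theorems about such families.

\begin{thm}[L\^e-Saito, \cite{lesaito}]\label{thm:ls}
If each $f_c$ has a critical point at $\0$, with value $0$ and with Milnor number independent of $c$, then Thom's $a_f$ condition holds along the $t$-axis.
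\end{thm}

\begin{thm}[Gabrielov \cite{gab}, Lazzeri \cite{laz}, L\^e \cite{le}]\label{thm:gll}
If all of the critical points of $f_c$ near $\0$ have the same critical value, then there is only one of them.
\end{thm}

\begin{thm}[Fern\'andez de Bobadilla-Pe{\l}ka, \cite{bp}]\label{thm:bp}
If the Milnor number of $f_c$ at $\0$ is constant, then so is its multiplicity.
\end{thm}

Massey \cite{massey} extended the first theorem to arbitrary critical loci, by expressing the $a_f$ condition through the micro-support of the vanishing cycles. The other two theorems concern the shape of the critical locus and the Taylor expansion of $f$, and it is less clear why vanishing cycles should control these. Indeed, according to \cite{openai}, multiplicity is not even a topological invariant. Theorem~\ref{thm:bp} was proved using Floer homology.

We show that both theorems are cases of a single estimate on micro-supports, which holds with no hypothesis on the singularities.

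\begin{defn}
An $m$-jet is a pair $(x,\gamma)$, where $x\in\U$ and $\gamma(s)=\gamma_1s+\dots+\gamma_ms^m$ with $\gamma_k\in\C^n$. Let $\pi:J_m\U\rightarrow\U$ be the projection from the space of $m$-jets, and write
$$f(x+\gamma(s))=\sum_j f^{(j)}(x,\gamma)s^j.$$
The {\bf jet scheme} $J_mV$ and, for $m\geq1$, the {\bf (restricted) contact locus} $X_m$ are
$$J_mV:=\{f^{(0)}=\dots=f^{(m)}=0\},\qquad X_m:=\{f^{(0)}=\dots=f^{(m-1)}=0,\ f^{(m)}=1\}.$$
For a locally closed $S\subseteq J_m\U$, put $[S]:=R\pi_!\Z_S$. For $Y\subseteq\U$, put $S_Y:=S\cap\pi^{-1}(Y)$. The stalk cohomology of $[S]$ at $x$ is then $H^*_c(S_x;\Z)$.
\end{defn}

Our main result is Theorem~\ref{thm:main}.

\medskip

\noindent{\bf Main Theorem}. {\it For all $m\geq 1$:
\begin{enumerate}
\item the micro-supports of $[X_m]$ and $[J_mV]$ are contained in $SS(\psi_f\Z_\U)$;
\item the micro-supports of $\Z_\Sigma$, $[(X_m)_\Sigma]$, and $[(J_mV)_\Sigma]$ are contained in $SS(\phi_f\Z_\U)$.
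\end{enumerate}
If $f$ is a polynomial and $m$ is sufficiently divisible, then $SS([X_m])=SS(\psi_f\Z_\U)$.}

\medskip

Here are three concrete consequences. In each of them, $\Sigma$ may have any dimension.

\begin{enumerate}
\item {\it The $a_f$ condition is a property of contact loci.} It forces all of the $[X_m]$ to be $\phi$-constructible along the submanifold in question, and for polynomials the converse holds (Corollary~\ref{cor:af}).

\item {\it Critical loci do not split.} If $|\partial f/\partial t|\leq C|\partial f/\partial z|$ near $\0\in\Sigma$, for instance if the $a_f$ condition holds along the $t$-axis, then the critical locus of $f_c$ in a small ball has the integral cohomology of a point (Corollary~\ref{cor:nonsplit}).

\item {\it Constant Euler characteristic implies equimultiplicity.} Take a Whitney stratification of $\Sigma$ alone, with no regularity condition involving the rest of $V$. If $\chi(F_x)$ is constant on the strata, then so are the multiplicity, the rank of the Hessian, and the cohomology of every contact locus (Corollary~\ref{cor:chi}).
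\end{enumerate}

The proof uses no Floer theory, Hodge theory, or resolution of singularities, except that the final equality relies on a formula of Denef and Loeser. We enlarge jets to Laurent polynomials. On the larger space, an integration by parts and the {\L}ojasiewicz inequality give the required estimate, and a change of contour carries it back to jets.

Section~\ref{sec:basic} collects the facts that we quote. Section~\ref{sec:main} contains the proofs, including a short one of Theorem~\ref{thm:bp} for analytic families. In Section~\ref{sec:relations}, we compare our results with earlier work and say what remains open.

\section{Basic Definitions and Results}\label{sec:basic}

All complexes of sheaves are bounded, and are extended by zero to the ambient space. We identify complex covectors with real ones by taking real parts. Our reference for the micro-support $SS$ is \cite{ks}. The complexes in the Main Theorem are complex constructible, as one sees by compactifying the fibers of $\pi$ to projective spaces.

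\begin{defn}
The closed relative conormal space $\Lambda\subseteq T^*\U$ is the closure of $\{(x,c\,d_xf)\ |\ x\in\U,\ c\in\C\}$. We write $\Lambda_Y$ for its part over $Y\subseteq\U$.
\end{defn}

For a complex submanifold $M\subseteq V$, the pair $(\U-\Sigma f,M)$ satisfies the $a_f$ condition if and only if $\Lambda_M\subseteq T^*_M\U$.

\begin{thm}[\cite{massey}, Theorems 2.10, 3.7, 3.12; see also \cite{bmm}]\label{thm:known}
With coefficients in $\Z$ or $\Q$, the nearby and vanishing cycles of the constant sheaf along $f$ have micro-supports $\Lambda_V$ and $\Lambda_\Sigma$, respectively.
\end{thm}

In \cite{massey}, the second set is described by the exceptional divisor of the blow-up of the Jacobian ideal. That blow-up is the projectivization of $\Lambda$, so the two descriptions agree. From the triangle relating $\Z_V$, $\psi_f\Z_\U$, and $\phi_f\Z_\U$, we obtain
\begin{equation}\label{eq:V}
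SS(\Z_V)\subseteq\Lambda.
\end{equation}

Following \cite{massey}, a complex constructible $\Adot$ is {\bf $\phi$-constructible along $M$} if, for every $x\in M$ and every germ $g$ vanishing at $x$ with $d_x(g_{|_M})\neq0$, the complex $\phi_g\Adot$ is zero near $x$.

\begin{thm}[\cite{massey}, Theorem 2.10 and Proposition 3.1]\label{thm:phi}
A point $x\in V(g)$ lies in the support of $\phi_g\Adot$ if and only if $(x,d_xg)\in SS(\Adot)$. Consequently, $\Adot$ is $\phi$-constructible along $M$ if and only if the part of $SS(\Adot)$ over $M$ lies in $T^*_M\U$.
\end{thm}

We also need a test for the micro-support which does not depend on the complex being tested.

\begin{lem}\label{lem:test}
Let $\Omega$ be an open ball centered at $x_0$, and let $\Gamma$ be an open convex cone of non-zero covectors containing $\xi_0$. There is a collection of locally closed subsets $\Delta\subseteq\Omega$ such that, for every complex $\Adot$ on $\Omega$:
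\begin{enumerate}
\item if $SS(\Adot)\cap(\Omega\times\Gamma)=\emptyset$, then $\hyp_c^*(\Delta;\Adot)=0$ for all $\Delta$;
\item if $\hyp_c^*(\Delta;\Adot)=0$ for all $\Delta$, then $(x_0,\xi_0)\notin SS(\Adot)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a closed convex cone $K^*\subseteq\Gamma\cup\{0\}$ with $\xi_0$ in its interior. Let $K:=\{v\ |\ \re\xi(v)\leq0\text{ for all }\xi\in K^*\}$, and let $h(x):=\re\xi_0(x-x_0)$. We use the sets $\Delta=(x+K)\cap\{h>-\epsilon\}$, where $\epsilon>0$ is fixed and $x$ runs through a neighborhood of $x_0$, both so small that $\overline\Delta\subseteq\Omega$. Item 2 is then \cite[5.1.1]{ks}.

For Item 1, note that the covectors in $SS(\Z_{x+K})$ lie in $-K^*$. By \cite[5.4.14]{ks}, the micro-support of $\Adot\otimes\Z_{x+K}$ lies in $SS(\Adot)-K^*$. This set misses $dh$, because $\xi_0+K^*\subseteq\Gamma$. The microlocal Morse lemma \cite[5.4.17]{ks}, applied to $h$, gives the vanishing.
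\end{proof}

\section{Main Theorems}\label{sec:main}

Fix $m\geq1$ and $x_0\in\U$. We first study the single equation
$$Y_m:=\{f^{(m)}=1\}\subseteq J_m\U.$$
Adding a constant to $f$ changes neither $Y_m$ nor $\Lambda$, so through Proposition~\ref{prop:Y} we assume that $f(x_0)=0$.

Choose a closed ball of radius $2r$ about $x_0$, contained in $\U$, on which the {\L}ojasiewicz inequality \cite{loj} holds:
\begin{equation}\label{eq:loj}
|f|^\theta\leq C_0|df|,\qquad \tfrac12\leq\theta<1.
\end{equation}
Let $\Omega$ be an open ball about $x_0$ of radius at most $r$. Fix $\eta$ with $0<\eta<\min(1-\theta,1/m)$. For small $\delta>0$, put
$$a:=\delta^\eta,\qquad N:=\lceil\delta^{-2}\rceil,\qquad \kappa:=a\sqrt{1+\log N}.$$
Thus $\kappa\rightarrow0$ as $\delta\rightarrow0$. The symbols $O$ and $o$ refer to this limit, and are uniform in $x$ and $\gamma$.

Let $E^\pm$ be the space of Laurent polynomials $\gamma^\pm=\sum_{k=1}^N\gamma_{\pm k}s^{\pm k}$, with $\gamma_{\pm k}\in\C^n$, normed by
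$$\|\gamma^\pm\|^2:=\sum_{k=1}^N k|\gamma_{\pm k}|^2.$$
By the Cauchy-Schwarz inequality, $\|\gamma^\pm\|\leq a$ implies that $|\gamma^+(s)|\leq\kappa$ for $|s|\leq1$ and $|\gamma^-(s)|\leq\kappa$ for $|s|\geq1$. So, writing $\gamma=\gamma^++\gamma^-$, the function
$$\Phi(x,\gamma):=\frac1{2\pi i}\int_{|s|=1}f(x+\gamma(s))\,\frac{ds}{s^{m+1}}$$
is analytic on a neighborhood of $\overline\Omega\times\{\|\gamma^\pm\|\leq a\}$. When $\gamma^-=0$, it equals $f^{(m)}(x,\gamma_1,\dots,\gamma_m)$.

The following lemma is the heart of the paper.

\begin{lem}\label{lem:key}
Suppose that $x\in\Omega$, $\|\gamma^\pm\|\leq a$, and $|\Phi(x,\gamma)-\delta|=\delta/3$. Suppose that $\lambda\in\C-\{0\}$ and $\mu_\pm\geq0$, with $\mu_\pm=0$ unless $\|\gamma^\pm\|=a$, are such that
\begin{equation}\label{eq:action}
\re(\lambda\Phi)+\mu_+\|\gamma^+\|^2-\mu_-\|\gamma^-\|^2
\end{equation}
has zero differential with respect to $\gamma$ at $(x,\gamma)$.

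Then, for small $\delta$, the covector $\xi:=\partial\Phi/\partial x$ is non-zero, and there are $c\in\C$ and a point $y$ with $|y-x|\leq2\kappa$ such that $|\xi-c\,d_yf|=o(|\xi|)$.
\end{lem}

\begin{proof}
We may assume that $|\lambda|=1$. On the unit circle, with its probability measure, put
$$w(s):=s^{-m}\,d_{x+\gamma(s)}f=\sum_{k\in\Z} w_ks^k.$$
Then $\xi=w_0$ and $\partial\Phi/\partial\gamma_k=w_{-k}$. We will show that $w$ is nearly constant.

\smallskip
\noindent{\it Low frequencies.} The hypothesis says that
\begin{equation}\label{eq:crit}
\lambda w_{-k}=-2\mu_\pm k\,\overline{\gamma_k}\qquad\text{for }1\leq\pm k\leq N.
\end{equation}
Since $s^mw(s)\cdot s\gamma'(s)=s\frac{d}{ds}f(x+\gamma(s))$, integration by parts gives $\sum_k k\,w_{-k}\cdot\gamma_k=m\Phi$. Put $e_\pm:=\sum_{k=1}^Nk^2|\gamma_{\pm k}|^2$. Substituting (\ref{eq:crit}), we find
$$2(\mu_+e_++\mu_-e_-)=-m\lambda\Phi.$$
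Both terms on the left are non-negative, so $\mu_\pm e_\pm\leq m\delta$. If $\mu_\pm\neq0$, then $e_\pm\geq\|\gamma^\pm\|^2=a^2$. Therefore
$$\sum_{0<|k|\leq N}|w_k|^2=4(\mu_+^2e_++\mu_-^2e_-)\leq 8m^2\delta^2/a^2.$$

\noindent{\it High frequencies.} For a smooth function $v=\sum v_ks^k$ on the circle, Parseval's identity gives
$$\sum_k|k||v_k|^2=\iint\frac{|v(s)-v(s')|^2}{|s-s'|^2}.$$
Apply this to $\gamma$ and to $v=s^mw=df\circ(x+\gamma)$. If $L$ is a Lipschitz constant for $df$, we obtain $\sum_k|k+m||w_k|^2\leq2L^2a^2$. Hence
$$\sum_{|k|>N}|w_k|^2\leq \frac{2L^2a^2}{N-m}=O(\delta^2).$$
The two estimates together give $\|w-w_0\|_{L^2}=O(\delta^{1-\eta})$.

\smallskip
\noindent{\it A lower bound.} By (\ref{eq:loj}), and because $1/\theta\leq2$,
$$\tfrac23\delta\leq|\Phi|\leq\int|f(x+\gamma)|\leq C_0^{1/\theta}\int|w|^{1/\theta}\leq\big(C_0\|w\|_{L^2}\big)^{1/\theta}.$$
So $\|w\|_{L^2}$ is at least a positive constant times $\delta^\theta$. As $\theta<1-\eta$, we conclude that
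\begin{equation}\label{eq:const}
w_0\neq0\qquad\text{and}\qquad\|w-w_0\|_{L^2}=o(|w_0|).
\end{equation}
Choose $s$ with $|w(s)-w_0|\leq\|w-w_0\|_{L^2}$, and take $y=x+\gamma(s)$ and $c=s^{-m}$.
\end{proof}

Let $B^+\subseteq E^+$ be the {\bf open} ball of radius $a$, and let $B^-\subseteq E^-$ be the {\bf closed} ball of radius $a$. Put
$$W:=\{(x,\gamma)\in\Omega\times B^+\times B^-\ |\ |\Phi-\delta|<\delta/3\},\qquad\Ldot_\delta:=Rp_!\Z_W,$$
where $p$ is the projection to $\Omega$.

\begin{lem}\label{lem:L}
Let $\Gamma$ be an open cone of non-zero covectors such that $\overline\Omega\times(\overline\Gamma-\{0\})$ is disjoint from $\Lambda$. Then $SS(\Ldot_\delta)\cap(\Omega\times\Gamma)=\emptyset$ for all small $\delta$.
\end{lem}

\begin{proof}
The sheaf $\Z_W$ is the tensor product of the constant sheaves on $\Omega\times B^+\times B^-$ and on $G:=\{|\Phi-\delta|<\delta/3\}$.

The micro-support of the constant sheaf on an open ball points outward, and on a closed ball it points inward. So the micro-support of the first factor consists of covectors
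$$\mu_+\,d\|\gamma^+\|^2-\mu_-\,d\|\gamma^-\|^2,$$
with $\mu_\pm$ as in Lemma~\ref{lem:key}.

That lemma, with $\mu_\pm=0$, shows that $d\Phi\neq0$ wherever $\|\gamma^\pm\|\leq a$ and $|\Phi-\delta|=\delta/3$. Thus, over $\{\|\gamma^\pm\|\leq a\}$, the non-zero covectors in $SS(\Z_G)$ are of the form $\re(\lambda\,d\Phi)$, at points where $|\Phi-\delta|=\delta/3$.

A covector of the first kind and a covector of the second kind cannot cancel, since $\xi\neq0$ in Lemma~\ref{lem:key}. By \cite[5.4.14]{ks}, $SS(\Z_W)$ consists of sums of such covectors.

The map $p$ is proper on the support of $\Z_W$. By \cite[5.4.4]{ks}, each non-zero covector in $SS(\Ldot_\delta)$ is therefore of the form $(x,\lambda\xi)$, with $\lambda$ and $\xi$ as in Lemma~\ref{lem:key}. After scaling to unit length, these lie within distance $o(1)$ of $\Lambda$. The conclusion follows by compactness.
\end{proof}

We do not claim that $\Ldot_\delta$ is isomorphic to a shift of $[Y_m]$. It is enough to factor a map through it.

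\begin{prop}\label{prop:Y}
$SS([Y_m])\subseteq\Lambda$.
\end{prop}

\begin{proof}
Let $(x_0,\xi_0)\notin\Lambda$. Choose $\Omega$ and a convex $\Gamma\ni\xi_0$ as in Lemma~\ref{lem:L}, and let $\Delta$ be one of the sets from Lemma~\ref{lem:test}. It suffices to show that $H_c^*((Y_m)_\Delta)=0$. By Lemmas~\ref{lem:test} and \ref{lem:L}, we know that
\begin{equation}\label{eq:zero}
H_c^*(W_\Delta)=0\qquad\text{for all small }\delta.
\end{equation}

Fix $R>0$, put $\rho:=\delta^{1/m}$, and consider the open subsets
$$P:=\{|f^{(m)}-\delta|<\delta/4,\ |\gamma_k|<R\rho^k\text{ for }1\leq k\leq m\}\ \subseteq\ T:=\{|f^{(m)}-\delta|<\delta/3\}$$
of $J_m\Omega$. Write $E^+=E'\times E''$, where $E'$ carries $\gamma_1,\dots,\gamma_m$ and $E''$ carries the remaining coefficients. Thus $J_m\Omega=\Omega\times E'$.

\smallskip
\noindent{\it Claim.} For small $\delta$, there is an open ball $Q\subseteq E''$ about $0$ with $P\times Q\times B^-\subseteq W$.

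\smallskip
Let $(x,\gamma')$ be in the closure of $P$, and let $\gamma^-\in B^-$. First, $\|\gamma'\|=O(\rho)=o(a)$, because $\eta<1/m$. Next, there is a $b>0$, independent of $\delta$, such that $|\gamma'(s)|\leq r/2$ for $|s|\leq b/\rho$. Since $|\gamma^-(s)|\leq\kappa$ for $|s|\geq1$, we may move the contour defining $\Phi$ out to $|s|=b/\rho$. This gives
$$|\Phi(x,\gamma'+\gamma^-)-\Phi(x,\gamma')|\leq \sup|df|\cdot\kappa\cdot(\rho/b)^m=o(\delta).$$
So the strict inequalities $\|\gamma^+\|<a$ and $|\Phi-\delta|<\delta/3$ hold on the compact set $\overline P\times\{0\}\times B^-$. They then hold on a neighborhood of it, which proves the claim.

\smallskip
The set $P\times Q\times B^-$ is open in $W$. The set $W^+:=W\cap\{\gamma^-=0\}$ is closed in $W$, and is open in $T\times E''$. We obtain maps
$$H^*_c(P_\Delta\times Q\times B^-)\longrightarrow H^*_c(W_\Delta)\longrightarrow H^*_c(W^+_\Delta)\longrightarrow H^*_c(T_\Delta\times E'').$$
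Their composite is restriction to $\gamma^-=0$, followed by extension by zero from $P_\Delta\times Q$ to $T_\Delta\times E''$. The restriction is an isomorphism, since $B^-$ is compact and contractible. So is $H_c^*(Q)\rightarrow H_c^*(E'')$. Hence, up to a shift of degrees, the composite is the natural map $H^*_c(P_\Delta)\rightarrow H^*_c(T_\Delta)$. By (\ref{eq:zero}), this map is zero.

Replacing $\gamma(s)$ by $\gamma(us)$ multiplies $f^{(m)}$ by $u^m$. Taking $u=1/\rho$, we see that
$$H^*_c\big(\{|f^{(m)}-1|<1/4,\ |\gamma_k|<R\}_\Delta\big)\longrightarrow H^*_c\big(\{|f^{(m)}-1|<1/3\}_\Delta\big)$$
is zero. This statement no longer involves $\delta$, and it holds for every $R$. Compactly supported cohomology commutes with increasing open unions, so we may drop the bounds on the $\gamma_k$.

The same substitution identifies the two resulting spaces with the products of $(Y_m)_\Delta$ with two concentric open disks. The map is therefore an isomorphism, with both sides equal to $H_c^{*-2}((Y_m)_\Delta)$. As it is zero, this group vanishes.
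\end{proof}

\begin{thm}\label{thm:main}
For all $m\geq 1$, the micro-supports of $[X_m]$ and $[J_mV]$ lie in $SS(\psi_f\Z_\U)$, and those of $\Z_\Sigma$, $[(X_m)_\Sigma]$, and $[(J_mV)_\Sigma]$ lie in $SS(\phi_f\Z_\U)$. If $f$ is a polynomial and $m$ is sufficiently divisible, then $SS([X_m])=SS(\psi_f\Z_\U)$.
\end{thm}

\begin{proof}
Removing the critical points which are not in $V$, we may assume that $\Sigma f=\Sigma$. Call a locally closed set $S$ of jets {\it good} if $SS([S])\subseteq\Lambda$. By Theorem~\ref{thm:known}, the inclusions amount to saying that the relevant sets are good.

We use two rules. If $S'$ is closed in $S$, and two of $S$, $S'$, $S-S'$ are good, then so is the third. Also, $S$ is good if and only if $S\times\R^k$ is, where the product is taken over $\U$.

The whole space $J_m\U$ is good, and so is $Y_m$. The inverse images under $f^{(m)}$ of the positive real axis and of its complement in $\C-\{0\}$ are $Y_m\times\R$ and $Y_m\times\R^2$. Hence $Z_m:=\{f^{(m)}=0\}$ is good.

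We now induct on $m$, starting from $J_0V=V$, which is good by (\ref{eq:V}). For $0\leq j<m$, let $O_j\subseteq J_m\U$ be the set where $f(x+\gamma(s))$ has order exactly $j$. We show that $O_j\cap Y_m$ and $O_j\cap Z_m$ are good.

Over $\U-V$, the function $f^{(m)}$ is affine and non-constant in $\gamma_m$. So $O_0\cap Y_m$ and $O_0\cap Z_m$ are bundles of complex affine spaces over $\U-V$, and are good.

For $j\geq1$, the set $O_j$ is the product of an affine space with $(J_{j-1}V\times\C^n)-J_jV$. It is good by induction. On $O_j$, the substitution $s\mapsto s+us^{m-j+1}$ fixes $f^{(j)}$ and adds $juf^{(j)}$ to $f^{(m)}$. It therefore gives homeomorphisms over $\U$
$$(O_j\cap Y_m)\times\C\ \cong\ O_j\ \cong\ (O_j\cap Z_m)\times\C,$$
and both intersections are good.

Removing the pieces $O_0,\dots,O_{m-1}$ in turn from $Y_m$ and from $Z_m$ leaves $X_m$ and $J_mV$. These are therefore good, which completes the induction.

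Over $V-\Sigma$, both $X_m$ and $J_mV$ are bundles of complex affine spaces, so their direct images there are shifts of $\Z_{V-\Sigma}$. Since $X_1$ is empty over $\Sigma$, the set $V-\Sigma$ is good. It follows that $\Sigma$, $(X_m)_\Sigma$, and $(J_mV)_\Sigma$ are good.

Finally, suppose that $f$ is a polynomial. The Milnor monodromies are quasi-unipotent, and only finitely many types occur. Choose $m$ so that all of their $m$-th powers are unipotent. By \cite[Theorem 1.1]{dl}, the Euler characteristic of $(X_m)_x$ is the Lefschetz number of the $m$-th power of the monodromy, which is now $\chi(F_x)$. So $[X_m]\otimes\Q$ and $\psi_f\Q_\U$ have the same characteristic cycle \cite[\S9.7]{ks}. A shift of $\psi_f\Q_\U$ is perverse, so the support of this cycle is all of $SS(\psi_f\Q_\U)=\Lambda_V$. Hence $\Lambda_V\subseteq SS([X_m])$.
\end{proof}

\begin{cor}\label{cor:af}
Let $M\subseteq V$ be a complex submanifold of $\U$. If $(\U-\Sigma f,M)$ satisfies the $a_f$ condition, then $\Z_\Sigma$ and all of the $[X_m]$ and $[J_mV]$ are $\phi$-constructible along $M$. Conversely, if $f$ is a polynomial and all of the $[X_m]$ are $\phi$-constructible along $M$, then the $a_f$ condition holds.
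\end{cor}

\begin{proof}
Combine Theorems~\ref{thm:known}, \ref{thm:phi}, and \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:chi}
Suppose that $\Sigma$ has a complex analytic Whitney stratification, with connected strata, such that $\chi(F_x)$ is constant on each stratum. Then the groups $H^*_c((X_m)_x;\Z)$ and $H^*_c((J_mV)_x;\Z)$ form local systems on each stratum. In particular, the following are constant on each stratum:
\begin{enumerate}
\item the multiplicity of $f$;
\item the integral homology of the Milnor fiber of the initial form of $f$;
\item the rank of the Hessian of $f$;
\item the dimensions of the $(J_mV)_x$, and hence, for polynomial $f$, the minimal log discrepancies $\operatorname{mld}_x(\C^n,c\operatorname{div}f)$ for all $c\geq0$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Theta$ be the union of the conormal spaces of the strata. A complex analytic Whitney stratification satisfies the $\mu$-condition of Kashiwara and Schapira \cite{teissier,trotman}. So a complex supported on $\Sigma$ has locally constant cohomology on the strata if and only if its micro-support lies in $\Theta$ \cite[8.4.1]{ks}.

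By hypothesis, the stalkwise Euler characteristic of $\phi_f\Q_\U$ is a linear combination of the characteristic functions of the strata. Its characteristic cycle is therefore supported in $\Theta$. Since a shift of $\phi_f\Q_\U$ is perverse, this gives $\Lambda_\Sigma\subseteq\Theta$. The first assertion now follows from Theorem~\ref{thm:main}.

The top non-zero group $H_c^*$ of a variety detects its dimension, and in particular whether it is empty. The multiplicity $\nu$ of $f$ at $x$ is the least $m$ for which $(X_m)_x\neq\emptyset$, which gives Item 1. The variety $(X_\nu)_x$ is the product of an affine space with the Milnor fiber of the initial form, so Poincar\'e duality gives Item 2. Item 3 follows, since the Milnor fiber of a quadratic form of rank $q\geq1$ has the homotopy type of $S^{q-1}$. For Item 4, use the formula for minimal log discrepancies in terms of these dimensions \cite{emy}.
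\end{proof}

We turn to families. Use coordinates $(t,z)$, and suppose that $\0\in\Sigma$ and that, near $\0$,
\begin{equation}\label{eq:fam}
|\partial f/\partial t|\leq C\,|\partial f/\partial z|.
\end{equation}
Equivalently, $(\0,dt)\notin\Lambda$. This holds whenever the $t$-axis lies in $V$ and the $a_f$ condition holds along it. Compare the null IPA-deformations of \cite{ipa}.

\begin{cor}\label{cor:nonsplit}
Assume (\ref{eq:fam}). For $0<|c|\ll\epsilon\ll1$, the critical locus of $f_c$ in the ball $B_\epsilon$ has the integral cohomology of a point.
\end{cor}

\begin{proof}
Near $\0$, we have $\Sigma f=\Sigma$, and (\ref{eq:fam}) shows that $\Sigma f_c=\Sigma\cap V(t-c)$. By Theorems~\ref{thm:phi} and \ref{thm:main}, the stalk of $\phi_t\Z_\Sigma$ at $\0$ is zero. This stalk is the reduced cohomology of $B_\epsilon\cap\Sigma\cap V(t-c)$.
\end{proof}

This contains Theorem~\ref{thm:gll}. To see it, subtract a function of $t$ so that the common critical value is $0$. Then $\{\partial f/\partial z=0\}=\Sigma f$ is a curve. Near $\0$, but away from it, $t$ is a submersion on this curve and the $a_f$ condition holds along it. So $\Lambda$ meets the image of $dt$ at most over $\0$. The two spaces have dimensions $n+1$ and $n$ in $T^*\U$, so they cannot meet in an isolated point. Hence (\ref{eq:fam}) holds.

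There is also a version for the contact loci of the individual functions $f_c$. Let $X_m^t\subseteq X_m$ and $J^t_mV\subseteq J_mV$ consist of the jets along which $t$ is constant. Their fibers over $(c,z)$ are the fibers over $z$ of the contact locus and the jet scheme of $f_c$.

\begin{thm}\label{thm:fam}
Assume (\ref{eq:fam}). Near $\0$, the micro-supports of $[X^t_m]$, $[J_m^tV]$, and their restrictions to $\Sigma$ lie in $\Lambda':=\{|\xi_t|\leq2C|\xi_z|\}$.
\end{thm}

\begin{proof}
Repeat the arguments above, letting $\gamma$ take its values in the $z$-directions only, and putting $w:=s^{-m}\partial f/\partial z$. By (\ref{eq:fam}), the inequality (\ref{eq:loj}) holds with $\partial f/\partial z$ in place of $df$. So the proof of (\ref{eq:const}) is unchanged. Now $\xi_z=w_0\neq0$ and, for small $\delta$,
$$|\xi_t|\leq\int|\partial f/\partial t|\leq C\|w\|_{L^2}\leq2C|\xi_z|.$$
Thus Lemma~\ref{lem:L} and Proposition~\ref{prop:Y} hold with $\Lambda'$ in place of $\Lambda$. So does the induction in Theorem~\ref{thm:main}, because $\Lambda\subseteq\Lambda'$ and $\partial f/\partial z\neq0$ outside $\Sigma$.
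\end{proof}

\begin{cor}\label{cor:mu}
In an analytic family $f_c$ of isolated singularities at $\0$ with constant Milnor number, the groups $H_c^*(\,\cdot\,;\Z)$ of the contact loci and jet schemes of $f_c$ over $\0$ are independent of $c$. In particular, the multiplicity is constant.
\end{cor}

\begin{proof}
By conservation of the Milnor number, $\Sigma$ is locally the $t$-axis, and Theorem~\ref{thm:ls} gives (\ref{eq:fam}). By Theorem~\ref{thm:fam}, the complexes $[(X^t_m)_\Sigma]$ and $[(J^t_mV)_\Sigma]$ have no non-zero multiple of $dt$ in their micro-supports. They are supported on the axis, so they are locally constant along it \cite[5.4.4, 5.4.5]{ks}. The multiplicity is read off as in Corollary~\ref{cor:chi}.
\end{proof}

\begin{exm}\label{exm}
For non-isolated singularities, the $a_f$ condition along a single submanifold does {\bf not} imply equimultiplicity along it. Let
$$f=x_1y_1^2+x_2y_2^2+t^2y_1y_2,$$
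and let $M$ be the $t$-axis. We have $|\partial f/\partial t|\leq2|t||y|^2$, and $|y|^2=O(|df|)$ everywhere. Near a point of $M-\{\0\}$, the function $f$ is non-degenerate in $y$, so $|y|=O(|df|)$. Thus $\partial f/\partial t=o(|df|)$ at every point of $M$, which is the $a_f$ condition. Yet the multiplicity is $3$ at $\0$ and $2$ on the rest of $M$.

Even $\chi(F_x)$ is constant on $M$. The Milnor fiber has the homotopy type of $S^1$ on $M-\{\0\}$. At $\0$, it is an affine bundle over $\{y\neq0\}\simeq S^3$. So the conclusion of Corollary~\ref{cor:af} cannot be improved to local constancy, and Corollary~\ref{cor:chi} needs a stratification of all of $\Sigma$.
\end{exm}

\section{Relations with the Work of Fern\'andez de Bobadilla and Pe{\l}ka}\label{sec:relations}

McLean \cite{mclean} characterized the multiplicity of an isolated singularity by the Floer cohomology of the iterates of the monodromy. Fern\'andez de Bobadilla and Pe{\l}ka \cite{bp} proved Theorem~\ref{thm:bp} by extending his spectral sequence to a ball whose radius is fixed throughout the family. They allow continuous families, which they reduce to analytic ones. They also obtain the constancy of the homology of the Milnor fiber of the initial form, from which Sampaio \cite{sampaio} deduced the constancy of the corank. Massey \cite{addendum} extended equimultiplicity to families with constant L\^e numbers, by reducing to the isolated case.

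The introduction of \cite{bp} raises the problem of proving Theorem~\ref{thm:bp} through the variation of contact loci. Musta\c{t}\u{a} \cite[Remark 4.11]{mustata} had asked how jet schemes behave in families with constant Milnor number. Corollary~\ref{cor:mu} determines their cohomological variation, although our proof is analytic rather than algebraic.

Our construction was suggested by the conjecture of Budur, Fern\'andez de Bobadilla, L\^e, and Nguyen \cite{bbln} that McLean's Floer groups are the compactly supported cohomology groups of the contact loci. When $\mu_+=\mu_-$, the function (\ref{eq:action}) is a symplectic action functional for the Hamiltonian $\re(\lambda s^{-m}f)$. Truncating its Fourier modes is in the spirit of Conley and Zehnder \cite{cz}, and the use of one open and one closed ball imitates hyperbolic localization \cite{braden}. We neither use nor prove the conjecture of \cite{bbln}. Because Proposition~\ref{prop:Y} only factors a map through $\Ldot_\delta$, no Floer complex has to be defined or computed, and non-isolated singularities cause no extra difficulty.

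We do not settle Zariski's multiplicity question for arbitrary topologically trivial families of non-isolated singularities. A trivialization need not preserve any Whitney stratification of $\Sigma$, so Corollary~\ref{cor:chi} does not apply directly. Example~\ref{exm} shows that a solution must use more than the $a_f$ condition and the Euler characteristics of the Milnor fibers along the parameter axis.

\end{document}
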